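# The restricted enveloping algebra is Koszul if and only if Lusztig's character formula holds

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $p\gg0$, Riche constructed a Koszul grading on the restricted enveloping algebra $u$ of a semisimple Lie algebra that is compatible with the antipode and the Frobenius structure. We construct a grading with both compatibilities for every $p$ greater than the Coxeter number. It is Koszul if and only if Lusztig's character formula holds. When the formula fails, $u$ has no nonnegative grading with semisimple degree-zero part.

## 1. Introduction

Let $G$ be a simply connected semisimple group over an algebraically closed field $k$ of characteristic $p>h$, where $h$ is the Coxeter number. Let $T$ be a maximal torus, $\mathbb X$ its character lattice, and $u$ the restricted enveloping algebra of $\mathfrak g=\operatorname{Lie}G$. The blocks $u_\lambda$ of $u$ are indexed by the orbits of $W_{\rm ext}=W\ltimes p\mathbb X$ on $\mathbb X$ under the dot action. The antipode $S$ maps $u_\lambda$ to $u_{-\lambda-2\rho}$. Put
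$$d_\lambda=\#\{\text{roots }\beta:\ \langle\lambda+\rho,\beta^\vee\rangle\notin p\mathbb Z\}.$$

For graded modules we set $(M\langle1\rangle)_i=M_{i-1}$. A grading of a finite-dimensional algebra $B$ is *positive* if $B_i=0$ for $i<0$ and $B_0$ is semisimple. A positive $\mathbb Z$-grading is *Koszul* if the graded groups $\operatorname{Ext}^i(B_0,B_0\langle j\rangle)$ vanish for $i\ne j$ [BGS].

We write **(L)** for Lusztig's character formula for all restricted weights in the principal block of $G$. Equivalently, the composition multiplicities of regular baby Verma $G_1T$-modules are the values at $1$ of Lusztig's periodic polynomials; see [Ka] and [AbK, (1.1)]. It holds for $G$ exactly when it holds for each almost simple factor.

### Previous results

- Andersen, Jantzen and Soergel [AJS] proved that (L) implies Koszulity of the regular blocks. Soergel conjectured that $u$ is Koszul for all $p>h$ ([So]; see the introduction of [R1]).
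- Riche [R1] proved that all blocks are Koszul under (L) and two further hypotheses on twisted differential operators on partial flag varieties. These are $R^{>0}\Gamma(\mathcal D^\lambda_{G/P})=0$ and the surjectivity of $U\mathfrak g\to\Gamma(\mathcal D^\lambda_{G/P})$. Both hold for $p\gg0$. The later work [AbK] on singular blocks assumes the same three hypotheses.
- Under these three hypotheses, the main theorem of [R2] gives a Koszul grading that is preserved by $S$ and satisfies $u_\lambda\cong(u_{-\lambda-2\rho})^\vee\langle d_\lambda\rangle$. Here $\vee$ is the linear dual, made into a left module through $S$.
- Without (L), Parshall and Scott have a nonnegative grading on the regular blocks (see [PS]). Their term "positive" does not include semisimplicity in degree zero.
- Williamson [Wi], with an appendix joint with Kontorovich and McNamara, showed that (L) fails for $\mathrm{SL}_n$ at primes that grow exponentially in $n$.

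### New results

**Theorem A.** *For every $p>h$, the algebra $u$ has a $\mathbb Z$-grading, compatible with the weight grading, with the following properties.*

1. *The antipode preserves degrees.*
2. *Each block $u_\lambda$ has a symmetrizing form that vanishes outside degree $d_\lambda$. Hence $u_\lambda\cong u_\lambda^*\langle d_\lambda\rangle$ as graded bimodules, and $u_\lambda\cong(u_{-\lambda-2\rho})^\vee\langle d_\lambda\rangle$ as graded left modules.*
3. *The following are equivalent:*
   - (a) *(L) holds;*
   - (b) *this grading is Koszul;*
   - (c) *$u$ admits some positive grading.*

So the two compatibilities of [R2] hold for all $p>h$, and the hypotheses on differential operators can be dropped. The remaining hypothesis (L) is necessary for Koszulity, whichever grading is used. Combining this with [Wi] gives:

**Corollary.** *Soergel's Koszulity conjecture is false. There is $c>1$ such that, for infinitely many $n$ and some prime $p>\max(n,c^n)$, the algebra $u(\mathfrak{sl}_n)$ has no positive grading. In particular, it is not isomorphic to the graded algebra of its radical filtration.*

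Theorem A follows from a statement about single blocks. We identify $\mathbb Z$-gradings of a finite-dimensional algebra $B$ with cocharacters of the reduced algebraic group $\operatorname{Aut}(B)$. The *mean degree* of a grading is $\sum_i i\dim B_i/\dim B$.

**Theorem B.** *Let $G$ be almost simple, $p>h$, and $B=u_\lambda$.*

1. *Each maximal torus $H\subset\operatorname{Aut}(B)$ has exactly one cocharacter $\gamma_H$ of mean degree $d_\lambda/2$ that commutes with all automorphisms and anti-automorphisms of $B$ normalizing $H$. We call these mutually conjugate gradings canonical.*
2. *If $B$ admits any positive grading, then its canonical gradings are Koszul.*
3. *If (L) holds, every block admits a positive grading. If one regular block admits a positive grading, then (L) holds.*

The main step is a rigidity theorem for gradings (§4). It shows that averaging an arbitrary grading over a finite group gives, up to an inner regrading, a multiple of the grading that comes from geometry.

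The geometric input is due to Bezrukavnikov–Mirković–Rumynin and Riche. Comparing gradings through tori of automorphisms is an idea used by Rouquier [Ro]. Proposition 3.2 is related to Kaledin's argument in [BM, §5.5], and to the fact that silting complexes over symmetric algebras are tilting [AI]. The use of ample line bundles in Proposition 4.3 is in the spirit of [BO]. For the natural grading of modular category $\mathcal O$, relations between positivity, Koszulity and character formulas appear in [AR].

## 2. Quoted results

Until §7, $G$ is almost simple. Modules are finite-dimensional, and $\operatorname{gr}B$ is the category of graded $B$-modules.

### 2.1. Representation theory

**(F1)** The algebra $u$ is symmetric [Sc], and each $u_\lambda$ is indecomposable [Ja, II.9.22]. The Chevalley anti-involution preserves every maximal two-sided ideal of $u$, since the associated duality fixes the simple modules [Ja, II.1.16, II.2.12].

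**(F2)** Every $W_{\rm ext}$-orbit contains a weight $\mu$ whose stabilizer is the Weyl group $W_P$ of a standard parabolic subgroup $P$ [BMR, Lemma 1.5.2]. Then $d_\mu=2\dim G/P$.

**(F3)** Let $\lambda$ be regular and let $\mu$ lie in the closure of its alcove. The translation functor $T_\mu^\lambda$ from $u_\mu$-modules to $u_\lambda$-modules is exact and faithful. It sends non-isomorphic indecomposable projectives to non-isomorphic indecomposable projectives. It depends only on the $W_{\rm ext}$-orbit of the pair $(\mu,\lambda)$, and it is compatible with translation of $G_1T$-modules. All regular blocks are Morita equivalent. See [Ja, II.9.22, II.11.10] and [R1, §4.3, (10.2.7)].

**(F4)** If (L) holds, the regular blocks have Koszul gradings [AJS, 18.17].

**(F5)** (L) is equivalent to Vogan's condition: whenever $\mu$ in (F3) lies on exactly one reflection hyperplane and $L$ is a simple $G_1T$-module in the block of $\mu$, the module $\operatorname{rad}(T_\mu^\lambda L)/\operatorname{soc}(T_\mu^\lambda L)$ is semisimple. See [AK], [Ja, Chapter II.D], and the introduction of [AbK].

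The radical and socle series of a $G_1T$-module are those of its restriction to $u$. So (L) holds as soon as $T_\mu^\lambda L$ has Loewy length at most $3$ for all such pairs $(\mu,\lambda)$ and all simple $u_\mu$-modules $L$.

### 2.2. Cotangent bundles

Let $\mathcal P=G/P$, $X=T^*\mathcal P$ and $d=\dim X$. We omit Frobenius twists. Let $\mathbb G_m$ dilate the fibres so that fibrewise linear functions have degree $2$ in $R=\Gamma(X,\mathcal O)$. Write $\{n\}$ for the twist by a character on $D^b\mathrm{Coh}^{\mathbb G_m}(X)$, normalized by $\operatorname{Hom}(\mathcal O,\mathcal O\{n\})=R_n$. Let $\mathcal L$ be the pull-back of an ample line bundle on $\mathcal P$.

**(X1)** We have $\omega_X\cong\mathcal O\{-d\}$, and $-1\in\mathbb G_m$ acts trivially on $X$.

**(X2)** The variety $X$ is closed in $\mathfrak g^*\times\mathcal P$, and $X\to\mathfrak g^*$ is generically finite onto its image by Richardson's theorem [Ric]. Hence $X\to\operatorname{Spec}R$ is projective and birational, and $\mathcal L$ is ample. The domain $R$ is finite over the subalgebra generated by $R_2$. The zero set of $R_{>0}$ is the zero section.

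**(X3)** Suppose $P\ne G$. By Demazure's theorem [De], valid in all characteristics, $G'=\operatorname{Aut}^0(\mathcal P)$ is a simple adjoint group and $R_2=H^0(\mathcal P,\mathcal T_{\mathcal P})$ is its Lie algebra. Either $G'$ has the type of $G$, or the pair of types is $(C_n,A_{2n-1})$, $(B_n,D_{n+1})$ or $(G_2,B_3)$. In every case $G'$ has Coxeter number $h$. As $p>h$, the $G'$-module $R_2$ is irreducible.

### 2.3. Graded localization

We need a lemma on forgetting a grading. Its proof is a standard factorization argument; compare [BV, §2].

**Lemma 2.1.** *Let $B$ be graded by an abelian group $\Lambda_0\times\Lambda$. Let $F:\mathcal D'\to\mathcal D$ be the functor between bounded derived categories of graded modules that forgets the $\Lambda$-grading. Let $\mathcal T\subset\mathcal D'$ be a thick subcategory stable under $\Lambda$-shifts. If $F(\mathcal T)$ generates $\mathcal D$ as a thick subcategory, then $\mathcal T=\mathcal D'$.*

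*Proof.* Write $(r)$ for the shift by $r\in\Lambda$, so that $\operatorname{Hom}(FC,FN)=\bigoplus_r\operatorname{Hom}(C,N(r))$. Let $\mathcal U$ consist of the objects $Z\in\mathcal D$ such that every morphism $FC\to Z$ factors through $F(C\to C')$, for some morphism $C\to C'$ with $C'\in\mathcal T$. The formula shows that $F(\mathcal T)\subset\mathcal U$. Clearly $\mathcal U$ is closed under $[\pm1]$ and summands.

Let $Z'\to Z\to Z''$ be a triangle with $Z',Z''\in\mathcal U$, and let $f:FC\to Z$. Factor $FC\to Z''$ through a morphism $C\to C''$ with $C''\in\mathcal T$, and complete this to a triangle $C_1\to C\to C''$. The map $FC_1\to Z$ lifts to $Z'$, so it factors through some $C_1\to C'$ with $C'\in\mathcal T$. Then $f$ factors through the cone of $C_1\to C\oplus C'$. This cone is an extension of $C''$ by $C'$, so it lies in $\mathcal T$. Thus $\mathcal U$ is thick, and $\mathcal U=\mathcal D$.

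Now factor the identity of $FC$ and take components of degree $0\in\Lambda$. This exhibits $C$ as a summand of an object of $\mathcal T$. ∎

Put $\Sigma=\langle1\rangle[1]$.

**Proposition 2.2** (Bezrukavnikov–Mirković–Rumynin, Riche). *Let $p>h$, and let $\mu$ and $P$ be as in (F2). There are a $\mathbb Z$-grading $\gamma$ of $B=u_\mu$, called geometric, and a $k$-linear triangulated equivalence*
$$K:D^b(\operatorname{gr}B)\xrightarrow{\ \sim\ }D^b\mathrm{Coh}^{\mathbb G_m}(X)$$
*with the following properties.*

- (a) $K\circ\Sigma\cong\{1\}\circ K$.
- (b) *For $n\gg0$, the object $K^{-1}(\mathcal L^n)$ is a module.*
- (c) *For $\lambda$ as in (F3), $T_\mu^\lambda$ lifts to an exact functor $\operatorname{gr}u_\mu\to\operatorname{gr}u_\lambda$ commuting with $\langle1\rangle$, where $u_\lambda$ has the geometric grading attached to $\lambda$.*

*Proof.* We assemble the references, to make clear that (L) is not needed. Let $Z$ be the derived fibre over $0$ of the parabolic Grothendieck map $\widetilde{\mathfrak g}_{\mathcal P}\to\mathfrak g^*$. For $p>h$ there is an equivalence $\mathrm{DGCoh}(Z)\cong D^b(B\text{-mod})$ ([R1, Theorems 3.4.1 and 3.4.14], recalled in [R2, §2.2]). It is given by $R\Gamma(\mathcal M\otimes-)$, where $\mathcal M$ is the splitting bundle of [BMR].

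The bundle $\mathcal M$ has no higher self-extensions, so it has a $\mathbb G_m$-equivariant structure. Any such structure grades $B$ and lifts the equivalence to a fully faithful functor
$$\mathrm{DGCoh}^{\rm gr}(Z)\to D^b(\operatorname{gr}B)$$
commuting with $\langle1\rangle$ [R1, §6.3, §10.2]. In [R1] and [R2], the extra hypotheses enter in choosing a particular equivariant structure and proving its properties. We take an arbitrary one.

Linear Koszul duality identifies $\mathrm{DGCoh}^{\rm gr}(Z)$ with $D^b\mathrm{Coh}^{\mathbb G_m}(X)$, and takes $\langle1\rangle[1]$ to $\{1\}$ [R2, §1.1]. This category is idempotent complete, so the essential image of the displayed functor is thick. The category $\mathrm{DGCoh}(Z)$ is generated by coherent sheaves on $\mathcal P$, and these have graded lifts. By Lemma 2.1 the displayed functor is an equivalence. This gives $K$ and (a).

Linear Koszul duality takes $\mathcal L^n$ to the corresponding line bundle on $\mathcal P\subset Z$. Thus $K^{-1}(\mathcal L^n)=R\Gamma(\mathcal P,\mathcal M|_{\mathcal P}\otimes\mathcal L^n|_{\mathcal P})$, and (b) is Serre vanishing.

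Finally, $T_\mu^\lambda$ corresponds to inverse image along a $\mathbb G_m$-equivariant morphism of derived fibres [R1, Proposition 5.4.3]. The equivariant inverse image is a graded lift. It is exact because $T_\mu^\lambda$ is. ∎

In §§3–5 we fix $B=u_\mu$, $\gamma$ and $K$ as in this proposition, with $d=d_\mu$. After tensoring $K$ with a power of $\mathcal L$, we may assume that
$$M_n:=K^{-1}(\mathcal L^n)\quad\text{is a module for all } n\ge0.$$
In $\operatorname{gr}B$ we have $\operatorname{Ext}^i(M_n,M_n)=H^i(\mathcal P,\mathcal O)$. This is $k$ for $i=0$ and zero otherwise.

## 3. Consequences of duality on $X$

**Lemma 3.1.** *The grading $\gamma$ has the following properties.*

- (a) *$\dim B_i=\dim B_{d-i}$. In particular, the mean degree is $d/2$.*
- (b) *Given primitive idempotents $e_i$ of degree $0$, there are integers $\epsilon_i$ such that all degrees occurring in $e_iBe_j$ are congruent to $\epsilon_i+\epsilon_j$ modulo $2$.*

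*Proof.* (a) Let $\mathcal F=K(B)$. For $n>0$ we have $\operatorname{Hom}(\mathcal F,\mathcal F\{n\})=\operatorname{Ext}^n(B,B\langle n\rangle)=0$. So $R_{>0}$ acts by zero on $\mathcal F$, and $\mathcal F$ has proper support. Serre duality and (X1) give
$$\operatorname{Hom}(\mathcal F,\mathcal G)^*\cong\operatorname{Hom}(\mathcal G,\mathcal F\{-d\}[d]).$$
Here $\mathcal F\{-d\}[d]=K(B\langle-d\rangle)$. Taking $\mathcal G=K(B\langle-i\rangle)$ gives $B_i^*\cong B_{d-i}$.

(b) The action of $-1\in\mathbb G_m$ splits $D^b\mathrm{Coh}^{\mathbb G_m}(X)$ into an even and an odd part, which $\{1\}$ exchanges. Let $\epsilon_i$ be the parity of the indecomposable object $K(Be_i)$. The claim follows from
$$(e_iBe_j)_m=\operatorname{Hom}\bigl(K(Be_i),K(Be_j)\{-m\}[m]\bigr).\qquad∎$$

**Proposition 3.2.** *Suppose that $B$ carries a positive $\mathbb Z$-grading for which there is an equivalence $K$ satisfying Proposition 2.2(a). Then this grading is Koszul.*

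*Proof.* Put $\mathcal F=K(B_0)$, and let $C=R\operatorname{Hom}_X(\mathcal F,\mathcal F)$ be the non-equivariant derived endomorphism complex. Then
$$H^m(C)=\bigoplus_j\operatorname{Ext}^{j+m}(B_0,B_0\langle j\rangle).$$
By positivity, the $i$-th term of a minimal graded projective resolution of $B_0$ is generated in degrees $\ge i$. Hence $H^m(C)=0$ for $m>0$.

Choose a Noether normalization $Q=k[t_1,\dots,t_d]\subset R$. The morphism $X\to\operatorname{Spec}Q$ is proper, and both varieties are smooth of dimension $d$ with trivial canonical bundle. The complex $R\mathcal Hom(\mathcal F,\mathcal F)$ is self-dual. Grothendieck duality therefore gives
$$C\cong R\operatorname{Hom}_Q(C,Q).$$
Since $C$ has cohomology in degrees $\le0$, the right side has cohomology in degrees $\ge0$. So $H^m(C)=0$ for $m\neq0$, which is Koszulity. ∎

## 4. Rigidity of gradings

### 4.1. A maximal torus

Fix a maximal torus $H\subset\operatorname{Aut}(B)$ containing the image of $\gamma$, and put $Y=X_*(H)\otimes\mathbb Q$. The elements of $Y$ are $\mathbb Q$-gradings of $B$.

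The automorphisms and anti-automorphisms of $B$ together form a linear algebraic group. The normalizer of $H$ in this group acts on $Y$ through a finite group $\Gamma$.

The torus $H$ acts on $B/\operatorname{rad}B$ through a product of projective linear groups, so it fixes a complete set of primitive orthogonal idempotents there. The map $B^H\to(B/\operatorname{rad}B)^H$ is onto with nilpotent kernel. Lifting gives a decomposition $1=\sum e_i$ into primitive orthogonal idempotents of $B$ fixed by $H$.

The conjugations by the elements $\sum t_ie_i$, with $t_i\in k^\times$, form a torus that commutes with $H$. It therefore lies in $H$. So $Y$ contains the subspace $I$ of *inner* gradings: those that put $e_iBe_j$ in degree $a_i-a_j$ for some $a_i\in\mathbb Q$.

**Theorem 4.1.** *If $d>0$, then $Y^\Gamma\subset\mathbb Q\gamma+I$.*

Assume $d>0$ for the rest of this section.

Let $\mathbf A$ be the group of automorphisms of $B$ preserving $\gamma$. It contains $H$. For $n\geq0$, let $\mathbf A_n$ be the linear algebraic group of pairs $(\alpha,\phi)$, where $\alpha\in\mathbf A$ and $\phi$ is a degree-preserving linear automorphism of $M_n$ with $\phi(bm)=\alpha(b)\phi(m)$.

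Since $\operatorname{Ext}^1(M_n,M_n)=0$, the orbit of $M_n$ in the variety of graded module structures on its underlying graded space is open (Voigt's lemma). So the image of $\mathbf A_n\to\mathbf A$ is an open subgroup, and $\mathbf A_n^0\to\mathbf A^0$ is onto. The kernel consists of the scalars.

Every $\delta\in Y$ therefore lifts to a rational cocharacter of $\mathbf A_n$. In other words, $M_n$ has a $\mathbb Q$-grading compatible with $\delta$ and with its given $\mathbb Z$-grading. This grading is unique up to shift.

The group $\mathbf A_0$ acts algebraically, through the bar complex, on
$$V:=\operatorname{Ext}^2(M_0,M_0\langle2\rangle)\cong R_2 .$$
Scalars act trivially. So each $\delta\in Y$ induces a $\mathbb Q$-grading of $V$, whose weights depend linearly on $\delta$. The grading $\gamma$ puts all of $V$ in degree $-2$.

### 4.2. Invariant gradings are constant on $V$

**Proposition 4.2.** *If $\delta\in Y^\Gamma$, then $V$ lies in a single $\delta$-degree.*

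*Proof.* *Step 1: the object $\mathcal F=K(B)$ satisfies $g^*\mathcal F\cong\mathcal F$ for all $g\in G'$.*

Let $q,a:G'\times X\to X$ be the projection and the action. Push $R\mathcal Hom(q^*\mathcal F,a^*\mathcal F)$ forward to $G'$ and take $\mathbb G_m$-invariants. The result is a perfect complex, because $X$ is proper over $\operatorname{Spec}R$ and each $R_n$ is finite-dimensional. Its derived fibre at $g$ computes the equivariant groups $\operatorname{Hom}(\mathcal F,g^*\mathcal F[i])$.

Since $\operatorname{Hom}(\mathcal F,\mathcal F[1])=0$, a minimal free model of this complex at $1\in G'$ has no term in degree $1$. So $\mathrm{id}_{\mathcal F}$ extends to a morphism $q^*\mathcal F\to a^*\mathcal F$ over $U\times X$, for some affine neighbourhood $U$ of $1$.

The support of its cone is closed, $\mathbb G_m$-stable, and disjoint from $\{1\}\times X$. As $\mathcal P$ is proper, we can shrink $U$ so that the support misses $U\times\mathcal P$. It is then empty, since $\mathbb G_m$ contracts $X$ to $\mathcal P$. As $U$ generates $G'$, the claim follows.

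*Step 2: $\mathbf A_0^0$ acts irreducibly on $V$.*

For $g\in G'$, the autoequivalence $\Psi=K^{-1}g^*K$ commutes with $\langle1\rangle$, and $\Psi B\cong B$ by Step 1. Since $H^j(N)_i=\operatorname{Hom}(B\langle i\rangle,N[j])$, the functor $\Psi$ preserves $\operatorname{gr}B$. The same formula gives natural isomorphisms of graded vector spaces $N\cong\Psi N$ for $N\in\operatorname{gr}B$. They are semilinear for the automorphism $\alpha\in\mathbf A$ that $\Psi$ induces on $B\cong\bigoplus_i\operatorname{Hom}(B\langle i\rangle,B)$.

The isomorphism $g^*\mathcal O\cong\mathcal O$ gives $\Psi M_0\cong M_0$, and hence an element $(\alpha,\phi)\in\mathbf A_0$. Represent the elements of $V$ by Yoneda extensions of $M_0$ by $M_0\langle2\rangle$. Then $\Psi$ and $(\alpha,\phi)$ act on them in the same way, apart from the identifications of the two end terms. Since $\operatorname{End}(M_0)=k$, the two operators on $V$ differ by a scalar.

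The operator defined by $\Psi$ is $g^*$ on $R_2$. So the image of $\mathbf A_0$ in $\mathrm{PGL}(V)$ contains the image of $G'$. As $G'$ is connected, the image of $\mathbf A_0^0$ contains it too. Irreducibility follows from (X3).

*Step 3.* Let $\mathbf L$ be the image of $\mathbf A_0^0$ in $\mathrm{GL}(V)$. It is connected and irreducible, hence reductive. The preimage $\widetilde H$ of $H$ in $\mathbf A_0^0$ is a maximal torus. Its image is a maximal torus of $\mathbf L$, and the Weyl group of $(\mathbf A_0^0,\widetilde H)$ maps onto that of $\mathbf L$ [Bo, 11.14, 11.20].

An element normalizing $\widetilde H$ fixes $\delta$, so it takes a lift of $\delta$ to another lift. The rational cocharacter of $\mathbf L$ defined by $\delta$ is therefore invariant under the Weyl group. Hence it is central, and it is scalar by Schur's lemma. ∎

### 4.3. Gradings trivial on $V$ are inner

**Proposition 4.3.** *If $\delta\in Y$ puts $V$ in degree $0$, then $\delta\in I$.*

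*Proof.* Grade $B$ by $\mathbb Z\times\mathbb Q$ using $(\gamma,\delta)$. Let $\mathcal D'$ be the bounded derived category of bigraded modules, and let $(r)$ be the shift of the second grading. We apply $K$ to objects of $\mathcal D'$ after forgetting the second grading. For $U,U'\in\mathcal D'$, the space
$$E^i(U,U')=\bigoplus_{j\in\mathbb Z,\ r\in\mathbb Q}\operatorname{Hom}_{\mathcal D'}\bigl(U,\Sigma^jU'(r)[i]\bigr)\cong\operatorname{Ext}^i_X(KU,KU')$$
is graded by $r$, compatibly with composition and with long exact sequences. Call it *pure* if only $r=0$ contributes. Choose a bigraded lift of each $M_n$, $n\ge0$.

*Step 1: the lifts can be shifted so that all $E^0(M_a,M_b)$ are pure.*

The algebra $E^0(M_0,M_0)=R$ is a domain. It is integral over the subalgebra generated by $R_2$, which has $\delta$-degree $0$. If $f\in R$ is homogeneous of nonzero $\delta$-degree, then a monic equation for $f$ over that subalgebra forces $f$ to be nilpotent, hence zero. So $R$ is pure.

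The $\delta$-homogeneous components of $E^0(M_0,M_n)=\Gamma(X,\mathcal L^n)$ are therefore $R$-submodules. By (X2) this module is torsion-free of rank one, so only one component is nonzero. Shift $M_n$ to make it pure.

Composition with a nonzero section of $\mathcal L^a$ embeds $E^0(M_a,M_b)$ in $E^0(M_0,M_b)$ and preserves $\delta$-degrees. So $E^0(M_a,M_b)$ is pure.

*Step 2: all $E^i(M_a,M_b)$ are pure.*

Let $\mathcal V$ be an equivariant vector bundle on $X$. For $n\gg0$, finitely many homogeneous sections generate $\mathcal V^\vee\otimes\mathcal L^n$. Dualizing gives an exact sequence of equivariant vector bundles
$$0\to\mathcal V\to\bigoplus_s\mathcal L^n\{m_s\}\to\mathcal V'\to0.\tag{$*$}$$

Call $U\in\mathcal D'$ *good* if $KU$ is a vector bundle and $E^0(U,M_l)$ is pure for all $l\ge0$. Each $M_b$ is good. Fix $a\ge0$. We show by induction on $i$ that $E^i(M_a,U)$ is pure for every good $U$. For $i<0$ this space is zero.

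Take $(*)$ for $\mathcal V=KU$, with $n\geq 0$ so large that $H^{>0}(X,\mathcal L^{n-a})=0$. As $U$ is good, the first arrow comes from a morphism $U\to N:=\bigoplus_s\Sigma^{m_s}M_n$ in $\mathcal D'$. Its cone $U'$ is good, because $KU'=\mathcal V'$ and $E^0(U',M_l)$ embeds in $E^0(N,M_l)$. Consider the exact sequence
$$E^{i-1}(M_a,U')\to E^i(M_a,U)\to E^i(M_a,N).$$
The first term is pure by induction. The last term is zero for $i\ne0$, and is pure for $i=0$ by Step 1. So the middle term is pure.

*Step 3: the $\mathcal L^n\{m\}$, with $n\ge0$ and $m\in\mathbb Z$, generate $D^b\mathrm{Coh}^{\mathbb G_m}(X)$ as a thick subcategory.*

It suffices to obtain every equivariant vector bundle $\mathcal V$. Iterating $(*)$ gives an exact sequence
$$0\to\mathcal V\to\mathcal W^0\to\dots\to\mathcal W^d\to\mathcal V''\to0,$$
where the $\mathcal W^j$ are sums of the stated line bundles and $\mathcal V''$ is a vector bundle. Since $\operatorname{Ext}^{d+1}(\mathcal V'',\mathcal V)=0$, the bundle $\mathcal V$ is a summand of the complex $\mathcal W^\bullet$.

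*Step 4.* For $r\in\mathbb Q$, let $\mathcal D'_r$ be the thick subcategory generated by the objects $M_n\langle m\rangle(r)$. By Step 2 these subcategories are mutually orthogonal. The finite direct sums of their objects thus form a thick subcategory, which is stable under all shifts. By Step 3 and Lemma 2.1 it is all of $\mathcal D'$.

The indecomposable bigraded module $Be_i$ therefore lies in some $\mathcal D'_{r_i}$. Consequently $\operatorname{Hom}_{\mathcal D'}(Be_i,Be_j\langle m\rangle(r))=0$ unless $r=r_i-r_j$. So $e_iBe_j$ lies in $\delta$-degree $r_j-r_i$, and $\delta\in I$. ∎

*Proof of Theorem 4.1.* Let $\delta\in Y^\Gamma$. By Proposition 4.2, $V$ lies in a single $\delta$-degree, and it lies in $\gamma$-degree $-2$. So there is $c\in\mathbb Q$ such that $\delta-c\gamma$ puts $V$ in degree $0$. By Proposition 4.3, $\delta-c\gamma\in I$. ∎

## 5. The canonical grading

All maximal tori of $\operatorname{Aut}(B)$ are conjugate, so it suffices to treat the torus $H$ of §4.1. We now allow $d=0$.

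**Lemma 5.1.** *There is an anti-automorphism $\tau$ of $B$ that normalizes $H$ and fixes every $e_i$. It acts on $I$ by $-1$.*

*Proof.* Start with the Chevalley anti-involution $\tau$. By (F1) it preserves $B$, and $B\tau(e_i)\cong Be_i$ for all $i$. After composing with an inner automorphism, we may assume that $\tau(e_i)=e_i$ for all $i$.

Now $H$ and $\tau H\tau^{-1}$ are maximal tori of the group of automorphisms fixing every $e_i$. After composing $\tau$ with an element of that group, we may assume they are equal. The last assertion holds because $\tau(e_iBe_j)=e_jBe_i$. ∎

**Proposition 5.2.** *Let $\gamma_H\in Y$ be the average of $\gamma$ over $\Gamma$. Then $\gamma_H$ is a $\mathbb Z$-grading of mean degree $d/2$, the difference $\gamma_H-\gamma$ lies in $I$, and $Y^\Gamma=\mathbb Q\gamma_H$.*

*Proof.* Lemma 5.1 gives $I\cap Y^\Gamma=0$. If $d=0$, then $B$ is the Steinberg block, a matrix algebra. In that case $Y=I$ and $\gamma_H=0$, and the statement is clear.

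Let $d>0$. The mean degree is a $\Gamma$-invariant linear form on $Y$. It vanishes on $I$ by Lemma 5.1, and it takes the value $d/2\neq0$ at $\gamma$ by Lemma 3.1(a). So it takes the value $d/2$ at $\gamma_H$, and Theorem 4.1 gives $\gamma_H\in\gamma+I$. Then $Y^\Gamma\subset\mathbb Q\gamma_H+I$, and hence $Y^\Gamma=\mathbb Q\gamma_H$.

It remains to prove integrality. Say that $\gamma_H-\gamma$ puts $e_iBe_j$ in degree $a_i-a_j$, and suppose $e_iBe_j\ne0$. The map $\tau:e_iBe_j\to e_jBe_i$ preserves $\gamma_H$-degrees. So there are $\gamma$-degrees $m$ of $e_iBe_j$ and $m'$ of $e_jBe_i$ with
$$m+a_i-a_j=m'+a_j-a_i .$$
By Lemma 3.1(b), $m\equiv m'\pmod 2$. Hence $a_i-a_j\in\mathbb Z$. ∎

This proves **Theorem B(1)**.

Since $B$ is indecomposable, we may take all $a_i\in\mathbb Z$. Raising the degrees in $e_iN$ by $a_i$ is then an equivalence from $\gamma$-graded modules $N$ to $\gamma_H$-graded modules. It commutes with $\langle1\rangle$ and with forgetting the grading. Therefore:

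> Parts (a) and (c) of Proposition 2.2 also hold for the gradings $\gamma_H$. (5.3)

*Proof of Theorem B(2).* The case $d=0$ is trivial, so let $d>0$. After conjugation, the given positive grading is a cocharacter $\delta$ of $H$.

An element of $Y$ is a positive grading exactly when every $H$-weight of $B/\operatorname{rad}B$ vanishes on it and every $H$-weight of $\operatorname{rad}B$ is positive on it. These conditions define a $\Gamma$-stable convex cone. So the $\Gamma$-average of $\delta$ is positive.

By Proposition 5.2 this average equals $c\gamma_H$ for some $c\in\mathbb Q$. Comparing mean degrees gives $c\geq0$. Moreover $c\ne0$, since $V\neq0$ shows that $B$ is not semisimple. Thus $\gamma_H$ is a positive $\mathbb Z$-grading. By (5.3) and Proposition 3.2 it is Koszul. ∎

**Lemma 5.4.** *For a canonical grading, $B$ has a symmetrizing form that vanishes outside degree $d$.*

*Proof.* Let $t$ be a symmetrizing form, which exists by (F1). Let $t_m$ be its restriction to $B_m$, extended by zero. Each $t_m$ vanishes on commutators, so $t_m=t(z_m\,\cdot\,)$ with $z_m$ central, and $\sum z_m=1$.

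The centre of $B$ is local, so some $z_m$ is a unit. Then $t_m$ is a symmetrizing form, and it pairs $B_i$ perfectly with $B_{m-i}$. The mean degree is therefore $m/2$, so $m=d$. ∎

## 6. Lusztig's formula: proof of Theorem B(3)

Suppose that a graded algebra has graded lifts $Q_x$ of its indecomposable projectives, one for each isomorphism class, such that:

> $\operatorname{Hom}(Q_x,Q_y)$ lies in degrees $\ge0$, and its degree-zero part is $k$ if $x=y$ and $0$ otherwise. (6.1)

Here $\operatorname{Hom}$ is the graded space of all module maps. Then every algebra $\operatorname{End}(\bigoplus Q_x^{n_x})^{\rm op}$ is positively graded. Conversely, the projectives generated in degree $0$ over a positively graded algebra satisfy (6.1). So admitting a positive grading is a Morita invariant.

**Lemma 6.2.** *If one regular block admits a positive grading, then the canonical gradings of all blocks are Koszul.*

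*Proof.* By (F3) and Theorem B(2), the canonical gradings of all regular blocks are Koszul. Let $\mu$ be as in (F2), and choose a regular $\lambda$ as in (F3). By (5.3) there are canonical gradings of $u_\mu$ and $u_\lambda$ for which $T_\mu^\lambda$ has a graded lift $\mathsf T$.

By (F3), we can shift graded lifts $Q_x$ of the indecomposable projective $u_\mu$-modules so that the $\mathsf TQ_x$ are pairwise non-isomorphic indecomposable projectives generated in degree $0$. Faithfulness gives degree-preserving embeddings
$$\operatorname{Hom}(Q_x,Q_y)\hookrightarrow\operatorname{Hom}(\mathsf TQ_x,\mathsf TQ_y).$$
So the $Q_x$ satisfy (6.1), and $u_\mu$ admits a positive grading. Apply Theorem B(2). ∎

If (L) holds, then (F4) and Lemma 6.2 show that all blocks are Koszul.

Conversely, suppose that one regular block admits a positive grading. By Lemma 6.2 all canonical gradings are positive. By Lemma 5.4 each $u_\nu$ then lies in degrees $0,\dots,d_\nu$.

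Let $(\mu,\lambda)$ be as in (F5), so that $d_\lambda-d_\mu=2$. Moving the pair by $W_{\rm ext}$, we may assume that $\mu$ is as in (F2). Let $\mathsf T$ be the graded lift of $T_\mu^\lambda$ as above.

Let $L$ be a simple $u_\mu$-module placed in degree $0$, and let $Q=u_\mu e$ be its graded projective cover. By Lemma 5.4, $Q_{d_\mu}\ne0$. This space is killed by the radical, so it lies in $\operatorname{soc}Q$. The socle is isomorphic to $L$, because $u_\mu$ is symmetric. We thus have graded maps $L\langle d_\mu\rangle\hookrightarrow Q\twoheadrightarrow L$, and hence
$$\mathsf TL\langle d_\mu\rangle\hookrightarrow\mathsf TQ\twoheadrightarrow\mathsf TL .$$

The module $\mathsf TQ$ is an indecomposable graded projective, so it lies in degrees $m,\dots,m+d_\lambda$ for some $m$. The surjection shows that $\mathsf TL$ lies in degrees $\ge m$. The injection shows that it lies in degrees $\le m+d_\lambda-d_\mu=m+2$.

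The radical of $u_\lambda$ lies in positive degrees, so $T_\mu^\lambda L$ has Loewy length at most $3$. By (F5), (L) holds. This completes the proof of Theorem B. ∎

## 7. Proof of Theorem A

First let $G$ be almost simple. The adjoint action of $T$ preserves each block and commutes with $S$. For each block $B$ we choose a maximal torus $H_B\subset\operatorname{Aut}(B)$ containing the image of $T$, in such a way that
$$H_{S(B)}=SH_BS^{-1}.$$

If $S(B)\ne B$, choose the torus for one of the two blocks and transport it to the other.

If $S(B)=B$, let $\mathbf C$ be the identity component of the centralizer of the image of $T$ in $\operatorname{Aut}(B)$. Since $S^2=1$ and $p\ne2$, conjugation by $S$ is a semisimple automorphism of $\mathbf C$. By Steinberg's theorem [St, Theorem 7.5], such an automorphism stabilizes a maximal torus $H_B$ of $\mathbf C$. This torus contains the image of $T$ and is maximal in $\operatorname{Aut}(B)$.

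Grade each block $B$ by $\gamma_{H_B}$. This grading commutes with $T$. Since $d_\lambda=d_{-\lambda-2\rho}$, the characterization in Theorem B(1) gives $S\gamma_{H_B}S^{-1}=\gamma_{H_{S(B)}}$. This is assertion (1).

Lemma 5.4 gives the form $t$ of assertion (2). The two graded isomorphisms are $a\mapsto(y\mapsto t(ya))$ and $a\mapsto(y\mapsto t(S(y)a))$.

Assertion (3) follows from Theorem B(2) and B(3). For (c)⇒(a), note that the connected group $\mathbb G_m$ fixes the central idempotents, so a positive grading of $u$ restricts to a positive grading of each block.

Now let $G=\prod G_j$, with each $G_j$ almost simple. Give $u=\bigotimes u(\mathfrak g_j)$ the tensor product of the gradings just constructed. The blocks of $u$ are tensor products of blocks, and $d_\lambda$ is additive. So (1) and (2) hold.

A tensor product of Koszul algebras is Koszul, which gives (a)⇒(b). The implication (b)⇒(c) is trivial. Suppose (c) holds, and fix $j$. The tensor product of the principal block of $u(\mathfrak g_j)$ with the Steinberg blocks of the other factors is a block of $u$, so it has a positive grading. It is Morita equivalent to the principal block of $u(\mathfrak g_j)$. By Theorem B(3), (L) holds for $G_j$. Since $j$ was arbitrary, (a) holds. ∎
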